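\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,mathtools}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb C}
\newcommand{\bR}{\mathbb R}
\newcommand{\bM}{\mathbb M}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\op}{\mathrm{op}}
\newcommand{\sa}{\mathrm{sa}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ran}{ran}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
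\DeclarePairedDelimiter{\ang}{\langle}{\rangle}

\begin{document}

\title{Polynomial relations and strong 1-boundedness for von Neumann algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hayes, Jekel and Kunnawalkam Elayavalli proved that Property (T) factors and the von Neumann algebras of Property (T) groups are strongly $1$-bounded. We obtain the same conclusion with no spectral gap. If a diffuse tracial von Neumann algebra has $d$ self-adjoint generators whose relations of degree at most $p$ force the first $L^2$-Betti number to vanish, then its $1$-bounded entropy is at most $(d-1)\log p$. In particular, every infinite finitely presented group with vanishing first $\ell^2$-Betti number is strongly $1$-bounded, with no assumption of soficity or on Fuglede--Kadison determinants. The method also covers Property (T) factors, and it yields $\mathrm{II}_1$ factors with any prescribed $1$-bounded entropy in $(0,\infty)$. The main tool is B\'ezout's inequality.
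\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}

Let $(M,\tau)$ be a diffuse tracial von Neumann algebra. Voiculescu's free entropy dimension \cite{V} measures in how many ways a generating tuple of $M$ can be imitated by large matrices. Jung \cite{J07} isolated a condition, \emph{strong $1$-boundedness}, which says that there are few such ways and which does not depend on the generators. Hayes \cite{H} refined it to a numerical invariant $h(M)\in\{-\infty\}\cup[0,\infty]$, the \emph{$1$-bounded entropy}, which is finite exactly when $M$ is strongly $1$-bounded.

Beyond the algebras for which $h\leq 0$ can be proved, two sources of strong $1$-boundedness are known. The first is Property (T). Building on \cite{JS}, Hayes, Jekel and Kunnawalkam Elayavalli \cite[Theorem 1.1]{HJK1} showed that $h(M)<\infty$ when $M$ has a Kazhdan tuple. This applies to Property (T) algebras with finite-dimensional center, and to tracial algebras generated by projective representations of Property (T) groups.

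The second source is cohomological. Jung \cite{J16} and Shlyakhtenko \cite{Sh} showed that $h(M)<\infty$ when the generators satisfy enough polynomial relations, provided that the spectral measure $\mu$ of an associated Jacobian satisfies $\int|\log t|\,d\mu(t)<\infty$; see \cite[Theorem 1.2]{HJK2}. This covers finitely presented \emph{sofic} groups with $\beta_1^{(2)}=0$. The recent preprint \cite{W} shows that strong $1$-boundedness is equivalent to $\beta_1^{(2)}=0$ for infinite finitely presented groups that are Connes-embeddable and satisfy the determinant conjecture.

Both approaches require quantitative control of a spectrum near zero. Our main result requires none. Suppose $x\in M_{\sa}^d$ generates $M$, and let $\cH=L^2(M)\otimes L^2(M)$ be the coarse bimodule. Each $\zeta\in\cH^d$ determines a derivation $\delta_\zeta\colon\bC\ang{t_1,\dots,t_d}\to\cH$ with $\delta_\zeta(t_j)=\zeta_j$, where $t_j$ acts on $\cH$ through $x_j$. Put
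\[
\beta_p(x)=\dim_{M\overline\otimes M^{\op}}\{\zeta:\delta_\zeta(f)=0\text{ whenever }f(x)=0\text{ and }\deg f\leq p\}-1.
\]
The inner derivations account for dimension $1$, so $d-1\geq\beta_1(x)\geq\beta_2(x)\geq\dots\geq0$.

\begin{thm}\label{thm:main}
Let $(M,\tau)$ be diffuse and generated by $x\in M_{\sa}^d$. Then
\[
h(M)\leq\sum_{p=1}^\infty\beta_p(x)\log\Bigl(1+\frac1p\Bigr).
\]
Thus $M$ is strongly $1$-bounded whenever $\sum_p\beta_p(x)/p<\infty$. If $\beta_p(x)=0$, then $h(M)\leq(d-1)\log p$.
\end{thm}

\begin{cor}\label{cor:groups}
Let $G$ be an infinite group presented by $d$ generators and relators of length at most $l$, where $l\geq2$. Then $h(M)\leq d\log(2l)$ in each of the following cases.
\begin{enumerate}[(i)]
\item $\beta_1^{(2)}(G)=0$, and $M$ is $L(G)$ or a twisted group von Neumann algebra of $G$.
\item $G$ has Property (T), and $M$ is any diffuse tracial von Neumann algebra generated by a projective representation of $G$.
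\end{enumerate}
\end{cor}

Every Property (T) group is a quotient of a finitely presented one \cite[Theorem 6.7]{Shalom}. So (ii) contains the group case of \cite[Theorem 1.1]{HJK1}, with a bound in which the Kazhdan constant does not appear. Part (i) removes soficity from Shlyakhtenko's theorem. It also contains the theorem of \cite{HK} on finitely presented inner amenable groups, since these have $\beta_1^{(2)}=0$ \cite{TD}.

An abstract Property (T) factor does not come with polynomial relations, but they can be produced by optimization. A \emph{dyadic system} in $M$ is the family $e=(e_I)$ of images of the indicator functions of dyadic intervals under a trace-preserving embedding $L^\infty[0,1]\to M$. Let $\cF$ be the uniform closure of the real dyadic step functions on $[0,1]^2$. The rule $1_{I\times J}\#\xi=e_I\xi e_J$ makes each $\varphi\in\cF$ act on every Hilbert $M$-$M$-bimodule as a self-adjoint operator of norm at most $\norm\varphi_\infty$.

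\begin{thm}\label{thm:critical}
There is a dense $G_\delta$ set $\cG\subseteq\cF$ with the following property. Let $B\leq M$ be tracial von Neumann algebras and let $e$ be a dyadic system in $B$. Let $V$ be a $*$-polynomial in $d$ variables, with coefficients in $B$ and degree at most $p$, where $p\geq2$. If $\varphi\in\cG$ and $u\in\cU(M)^d$ is a critical point of
\begin{equation}\label{eq:energy}
u\mapsto\Re\tau(V(u))+\frac12\sum_{j=1}^d\ang{\varphi\#u_j,u_j},
\end{equation}
then $h(W^*(B,u):M)\leq h(B:M)+d\log(2p)$.
\end{thm}

Here $h(B:M)$ is the entropy of $B$ in the presence of $M$. In Section \ref{sec:T} we deduce from Theorem \ref{thm:critical} that Property (T) algebras with finite-dimensional center are strongly $1$-bounded. All the classes of examples listed in \cite[Theorem 1.1]{HJK1} are thereby recovered.

It is natural to ask whether bounds of this kind can be improved to $h\leq0$. As noted in \cite{HJK1}, and again in \cite[\S16]{Mac}, no algebra with $0<h<\infty$ was known. We show that such algebras exist.

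\begin{thm}\label{thm:values}
Every $t\in(0,\infty)$ is the $1$-bounded entropy of a $\mathrm{II}_1$ factor with separable predual. Moreover, Theorem \ref{thm:critical} is sharp up to a constant factor: there is $c>0$ such that, for all large $p$ and all $d$ large in terms of $p$, it has an instance with $0\leq h(B:M)<\infty$ and
\[
h(W^*(B,u):M)\geq h(B:M)+cd\log p.
\]
\end{thm}

\begin{cor}\label{cor:trace}
Strong $1$-boundedness is not preserved by countable direct sums, and it depends on the choice of faithful normal tracial state.
\end{cor}

\subsection{Discussion of Theorem \ref{thm:main}}

The proofs in \cite{J16,HJK1,HJK2} pass from each scale to a smaller one, and a spectral hypothesis is needed to sum the errors. We treat all scales in the same way. A separated set of approximate solutions of the relations is moved, with negligible loss, onto one algebraic variety. The dimension of that variety is a small multiple of $n^2$ and its degree is at most $p^{dn^2}$. The scale then enters the count only through the small dimension.

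Bounding the metric entropy of algebraic sets by their degree goes back to Vitushkin; see \cite{YC}. \c Stefan \cite{St} used systems of algebraic equations for volume estimates in free entropy. The link between free Jacobians and microstates is taken from \cite{J16,Sh,HJK2}. The examples in Theorem \ref{thm:values} imitate the spherical $p$-spin glass, which has exponentially many local maxima \cite{ABC}. Lemma \ref{lem:peaks} is an overlap gap argument in the sense of \cite{Ga}.

We do not decide whether every Property (T) factor has $h\leq0$. By \cite[Proposition 1.2]{HJK1}, that is equivalent to strong $1$-boundedness of all Property (T) algebras. Theorem \ref{thm:values} shows that it cannot follow from finiteness of $h$ alone. We also leave open whether $\beta_p(x)\to0$ suffices in Theorem \ref{thm:main}, and we do not reprove \cite[Theorem 1.1]{HJK1} for arbitrary Kazhdan tuples in algebras with infinite-dimensional center.

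\subsection{Organization of the paper}

Section \ref{sec:background} fixes notation and introduces a conditional entropy. Theorem \ref{thm:main} and Corollary \ref{cor:groups} are proved in Section \ref{sec:main}. Section \ref{sec:critical} treats critical points and Property (T) factors, and Section \ref{sec:examples} constructs the examples.

\section{Background}\label{sec:background}

\subsection{Microstate spaces and $1$-bounded entropy}

Matrices carry the normalized trace $\tr_n$. For tuples, $\norm{x}_2^2=\sum_j\norm{x_j}_2^2$ and $\norm x_\infty=\max_j\norm{x_j}$. A non-self-adjoint variable stands for its real and imaginary parts.

Let $z=(z_i)_{i\in I}$ be a self-adjoint family, with cutoffs $R_i\geq\norm{z_i}$. Its law $\ell_z\colon f\mapsto\tau(f(z))$ lies in the weak$^*$ compact space of laws obeying these cutoffs. For an open set $\cO$ of such laws, $\Gamma^{(n)}(\cO)$ is the set of families in $\bM_n(\bC)_{\sa}$ with law in $\cO$. For finite $F\subseteq I$, let
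\[
h_\eta(z_F:z)=\inf_{\cO\ni\ell_z}\limsup_{n\to\infty}\frac1{n^2}\log K^{\mathrm{orb}}_\eta\{Z_F:Z\in\Gamma^{(n)}(\cO)\},
\]
where $K_\eta^{\mathrm{orb}}$ is the least number of $\norm\cdot_2$-balls of radius $\eta$ whose unitary conjugates cover the set. If $z$ generates $M$ and $z_J$ generates $N$, then $h(N:M)$ is the supremum of $h_\eta(z_F:z)$ over $\eta>0$ and finite $F\subseteq J$. It is independent of the generators and cutoffs \cite{H}, \cite[Appendix A]{HJK3}, and $h(M)=h(M:M)$.

We use the following facts about diffuse algebras. The first three are from \cite{H} and are listed in \cite[\S2.3]{HJK1}. For the last, see \cite[\S4.1 and Proposition 1.3]{HJK1}.
\begin{enumerate}[(F1)]
\item $h(N:M)$ increases with $N$ and is at most $0$ if $N$ is hyperfinite. Also $h(M)=h(M:M^\omega)$.
\item $h(N_1\vee N_2:M)\leq h(N_1:M)+h(N_2:M)$ if $N_1\cap N_2$ is diffuse.
\item $h(N:M)$ is unchanged on adjoining to $N$ unitaries $w$ for which $wNw^*\cap N$ is diffuse. In particular, $h(M)\leq0$ if $M$ has diffuse center.
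\item If $M=\bigoplus_jM_j$ is Connes-embeddable and $M_j$ has weight $\lambda_j$, then $\sup_j\lambda_j^2h(M_j)\leq h(M)\leq\sum_j\lambda_j^2h(M_j)$. If $M$ is a $\mathrm{II}_1$ factor, then $h(M^t)=t^{-2}h(M)$.
\end{enumerate}

\subsection{Conditional entropy}

Let $x$ be a finite tuple and $b$ a countable family. Write $P_\eta$ for the largest size of an $\eta$-separated subset with respect to $\norm\cdot_2$, and define
\[
k_\eta(x\mid b)=\inf_{\cO\ni\ell_{x,b}}\limsup_{n\to\infty}\frac1{n^2}\log\sup_YP_\eta\{X:(X,Y)\in\Gamma^{(n)}(\cO)\}.
\]
By its form, this is an upper semicontinuous function of $\ell_{x,b}$.

\begin{lemm}\label{lem:uniform}
Let $\cC$ be a compact set of laws of pairs $(x,b)$ on which $k_\eta<c$. There are an open set $\cO\supseteq\cC$, a finite set $F$ of indices and $\theta>0$ such that, for all large $n$ and every tuple $Y'$ of $n\times n$ matrices, the set
\[
\{X:(X,Y)\in\Gamma^{(n)}(\cO)\text{ for some $Y$ with }\max_{i\in F}\norm{Y_i-Y_i'}_2<\theta\}
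\]
is covered by at most $e^{cn^2}$ balls of radius $\eta$.
\end{lemm}

\begin{proof}
By compactness, there is an open $\cO_0\supseteq\cC$ such that, for large $n$, every fiber of $\Gamma^{(n)}(\cO_0)$ has $P_\eta\leq e^{cn^2}$. Moments are uniformly $\norm\cdot_2$-continuous under the cutoffs. We can therefore choose $\cO,F,\theta$ so that $(X,Y'')\in\Gamma^{(n)}(\cO_0)$ whenever $(X,Y)\in\Gamma^{(n)}(\cO)$ and $Y''$ obeys the cutoffs and is within $2\theta$ of $Y$ on $F$. If the displayed set is nonempty, let $Y''$ be the witness for one of its members. The whole set then lies in the fiber over $Y''$.
\end{proof}

Suppose $b$ and a finite tuple $y$ lie in $B\leq M$, and $z$ is a generating family of $M$ containing $x,y,b$ and generators of $B$. Cover the microstates of $(b_F,y)$ orbitally at scale $\min(\theta,\eta)$, and apply the lemma to each center. This gives
\begin{equation}\label{eq:chain}
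h_{2\eta}(x,y:z)\leq h(B:M)+k_\eta(x\mid b).
\end{equation}

\subsection{Relations and Jacobians}\label{sec:jacobians}

A \emph{relation} of $x\in M_{\sa}^d$ over $b$ is a polynomial $f$ with $f(x,b)=0$. Its degree means its degree in the variables $t$ that stand for $x$. Extend $\delta_\zeta$ by zero on the variables that stand for $b$. For a finite tuple $f$ of polynomials, the map $\zeta\mapsto\delta_\zeta(f)$ is given by a matrix $\partial f$ over the algebraic tensor product $M\odot M^{\op}$, the free Jacobian. Let
\[
\nu_p(x\mid b)=\inf_f\dim\ker\partial f,
\]
where $f$ ranges over finite tuples of relations of degree at most $p$. By continuity of dimension, this is the dimension of the common kernel, so $\nu_p(x\mid\emptyset)=\beta_p(x)+1$. Taking real and imaginary parts, we may assume that the relations are self-adjoint.

For matrices, the derivative of $X\mapsto f(X,Y)$ is a real linear map on $\bM_n(\bC)_{\sa}^d$. Its complexification is $\partial f(X,Y)$, acting through $\bM_n(\bC)\otimes\bM_n(\bC)^{\op}=\operatorname{End}(\bM_n(\bC))$. The moments of $(\partial f)^*\partial f$ are polynomials in the moments of $(X,Y)$. Consequently, $n^{-2}$ times the counting measure of the singular values of the derivative tends weakly to the spectral measure of $|\partial f|$, of mass $d$, as $\ell_{X,Y}\to\ell_{x,b}$; compare \cite[\S3.2]{HJK2}.

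\subsection{Gaussian and volume estimates}

We need three standard facts.
\begin{enumerate}[(G1)]
\item If $a\geq b$, the singular values of a standard real Gaussian $a\times b$ matrix lie within $\sqrt b+s$ of $\sqrt a$ with probability at least $1-2e^{-s^2/2}$. The norm of a complex Gaussian $m\times m$ matrix with entries of variance $1/m$ tends to $2$ in probability. See \cite{DS}.
\item The expected supremum of a centered Gaussian process increases with the variances of its increments (Sudakov--Fernique). If the process is bounded and all variances are at most $\sigma^2$, the supremum deviates from its mean by $s$ in a given direction with probability at most $e^{-s^2/2\sigma^2}$. See \cite[Chapter 2]{AT}.
\item For $0<s\leq2$, a $\norm\cdot_2$-ball of radius $s$ in $\cU(n)$ has Haar measure between $(s/C)^{n^2}$ and $(Cs)^{n^2}$, where $C$ is universal \cite{Sz}.
\end{enumerate}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

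We begin by counting separated regular points of a variety.

\begin{lemm}\label{lem:bezout}
Let $g_1,\dots,g_r$ be real polynomials on Euclidean $\bR^N$, with $\deg g_i\leq p_i$ and $p_i\geq1$. Let $\Sigma$ be an $\eta$-separated subset of a ball of radius $\rho$, consisting of common zeros at which $dg_1,\dots,dg_r$ are linearly independent. Put $m=N-r$. Then
\[
|\Sigma|\leq p_1\cdots p_r\,(CN/m)^m,
\]
where $C$ depends only on $\rho/\eta$, and the last factor is $1$ if $m=0$.
\end{lemm}

\begin{proof}
Comparing volumes gives $|\Sigma|\leq(1+2\rho/\eta)^N$. Choose an integer $L$ with $L\eta^2/4\rho^2\geq\log(1+2\rho/\eta)$. For $y\in\Sigma$, let $Q_y(v)=(1-|v-y|^2/4\rho^2)^{LN}$. The matrix $(Q_y(v))_{v,y\in\Sigma}$ has diagonal entries $1$ and other entries in $[0,1/|\Sigma|]$, so it is invertible. Hence every function on $\Sigma$ is the restriction of a polynomial of degree at most $2LN$.

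By the implicit function theorem, $\Sigma$ lies in the union $W$ of the $m$-dimensional irreducible components of the complex zero set of the $g_i$. B\'ezout's inequality \cite{He} gives $\deg W\leq p_1\cdots p_r$. By Chardin's bound \cite{Ch}, the polynomials of degree at most $D$, restricted to a reduced variety $W$ of pure dimension $m$, span a space of dimension at most $\deg W\binom{D+m}{m}$. Finally, $\binom{2LN+m}m\leq(e(2L+1)N/m)^m$.
\end{proof}

The next proposition passes from approximate solutions to exact ones.

\begin{prop}\label{prop:count}
Let $x\in M_{\sa}^d$ have cutoff $R$, let $b$ be a countable family, and write $\nu_q=\nu_q(x\mid b)$. For all $p\geq1$ and $\eta>0$,
\[
k_\eta(x\mid b)\leq\sum_{q=1}^{p-1}\nu_q\log\Bigl(1+\frac1q\Bigr)+\psi_\eta(\nu_p).
\]
Here $\psi_\eta(\nu)=\nu\log(C_0/\nu)$ and $\psi_\eta(0)=0$, where $C_0\geq ed$ depends only on $d,R,\eta$.
\end{prop}

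\begin{proof}
Fix $\eps>0$. Choose $s_0>0$ and, for each $q\leq p$, a tuple $f_q$ of self-adjoint relations of degree at most $q$, such that the spectral measure of $|\partial f_q|$ gives $[0,s_0]$ mass less than $\nu_q+\eps$. Let $t>0$ be small. The constants $C,C_1,s$ below depend on $\eps$, $s_0$, the $f_q$ and the cutoffs, but not on $n$ or $t$.

By Section \ref{sec:jacobians}, there is a neighborhood $\cO$ of $\ell_{x,b}$ such that the following holds for $(X,Y)\in\Gamma^{(n)}(\cO)$. The map $F_q=f_q(\cdot,Y)$ satisfies $\norm{F_q(X)}_2\leq t^2$, and $DF_q(X)$ has at least $(d-\nu_q-\eps)n^2$ singular values above $s_0$. Fix a large $n$, a family $Y$, and an $\eta$-separated subset $\Sigma$ of the fiber over $Y$.

\emph{Step 1. We select independent equations.} Let $r_0=0$ and $r_q=\max(0,\lfloor(d-\nu_q-2\eps)n^2\rfloor)$. Let $\Pi_q$ be independent Gaussian matrices, with entries of variance $n^{-2}$, from the target of $F_q$ to $\bR^{r_q-r_{q-1}}$. Put
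\[
G=(\Pi_1F_1,\dots,\Pi_pF_p)\colon\bM_n(\bC)_{\sa}^d\to\bR^{r_p}.
\]
Fix $X\in\Sigma$ and write $A=DG(X)=(A_1,\dots,A_p)$. When $r_q>r_{q-1}$, let $E_q$ be the intersection of $\bigcap_{i<q}\ker A_i$ with the spectral subspace $\{|DF_q(X)|>s_0\}$. Then $\dim E_q\geq r_q-r_{q-1}+\eps n^2$. Conditionally on $\Pi_1,\dots,\Pi_{q-1}$, the map $A_q|_{E_q}$ is a Gaussian matrix composed with a positive operator that is at least $s_0$. By (G1), with probability tending to $1$ uniformly in $X$, we have $\norm{\Pi_q}\leq C$ and
\[
\norm{P_{E_q}A_q^*\alpha}_2\geq\frac{\eps s_0}{4\sqrt d}|\alpha|\qquad\text{for all such $q$ and all $\alpha$}.
\]
Since $P_{E_q}A_i^*=0$ for $i<q$, it follows that $|\alpha_q|\leq C(\norm{A^*\alpha}_2+\sum_{i>q}|\alpha_i|)$ for $\alpha=(\alpha_1,\dots,\alpha_p)$. Downward induction on $q$ gives $\norm{A^*\alpha}_2\geq s|\alpha|$ for some $s>0$.

By averaging, we can fix the $\Pi_q$, with norms at most $C$, so that for at least half of the points $X\in\Sigma$ the map $DG(X)$ has a right inverse $T_X$ of norm at most $1/s$. Call these points \emph{good}.

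\emph{Step 2. We move many good points onto one level set of $G$.} Let $\mu$ be the centered Gaussian measure on $\bR^{r_p}$ with covariance $t^2n^{-2}$. For good $X$, consider the convex set
\[
\Omega_X=\{v:|v|<C_1t,\ \norm{T_Xv}_\infty<C_1t\}.
\]
We have $\int|v|^2d\mu\leq dt^2$. For a unit vector $\xi\in\bC^n$, the Gaussian variable $\ang{(T_Xv)_j\xi,\xi}$ has variance at most $t^2/(s^2n)$. A union bound over a $\frac14$-net of the unit sphere, of size at most $9^{2n}$, shows that $\mu(\Omega_X)\geq\frac12$ for a suitable $C_1$.

Since the $f_q$ are fixed polynomials, $\norm{DG(X+Z)-DG(X)}\leq C\norm Z_\infty$ when $\norm Z_\infty\leq1$. Also $|G(X)|\leq Ct^2$. So the map $\Psi_X(v)=G(X+T_Xv)$ satisfies
\[
\norm{D\Psi_X(v)-1}\leq Ct,\qquad|\Psi_X(v)-v|\leq Ct^2\qquad(v\in\Omega_X).
\]
For small $t$, it is injective on $\Omega_X$, with Jacobian determinant at least $(1-Ct)^{dn^2}$. Moreover $|\Psi_X(v)|^2\leq|v|^2+Ct^3$, so the density of $\mu$ at $\Psi_X(v)$ is at least $e^{-Ctn^2}$ times its density at $v$. Therefore
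\[
\mu(\Psi_X(\Omega_X))\geq\tfrac12e^{-Ctn^2}.
\]
By Fubini's theorem, some $y$ belongs to $\Psi_X(\Omega_X)$ for at least $\frac14e^{-Ctn^2}|\Sigma|$ good points $X$. Each of these is within $\sqrt d\,C_1t<\min(1,\eta/4)$ of a solution of $G=y$ at which $DG$ is surjective.

\emph{Step 3. We count.} These solutions are $\eta/2$-separated and lie in a ball of radius $R\sqrt d+1$. Apply Lemma \ref{lem:bezout} with $N=dn^2$. The logarithm of the product of the degree bounds is
\[
\sum_{q=1}^p(r_q-r_{q-1})\log q=\sum_{q=1}^{p-1}(r_p-r_q)\log\Bigl(1+\frac1q\Bigr),
\]
and $r_p-r_q\leq N-r_q\leq(\nu_q+2\eps)n^2+1$. As $\psi_\eta$ is increasing on $[0,d]$, we obtain
\[
k_\eta(x\mid b)\leq Ct+\sum_{q<p}(\nu_q+2\eps)\log\Bigl(1+\frac1q\Bigr)+\psi_\eta(\min(d,\nu_p+2\eps)).
\]
Let $t\to0$ and then $\eps\to0$.
\end{proof}

It remains to remove the inner derivations. We do this with relations of degree one, which cost nothing in B\'ezout's inequality. They put the generators in a block Hessenberg form.

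\begin{lemm}\label{lem:gauge}
Let $M=W^*(x)$ be diffuse and $\eps>0$. There is a countable family $b$, generating a diffuse hyperfinite subalgebra of $M$, such that $\nu_q(x\mid b)\leq\beta_q(x)+3\eps$ for all $q\geq1$.
\end{lemm}

\begin{proof}
Let $z$ be the central projection for which $Mz$ is of type I and $M(1-z)$ is of type $\mathrm{II}_1$. Choose a projection $e_0$ with central support $1-z$ and $\tau(e_0)\leq\eps$. List the monomials as $w_0=1,w_1,\dots$, by length and then lexicographically. Let $e_i$ be the join of the range projections of $w_0(x)e_0,\dots,w_i(x)e_0$, and let $e_{-1}=0$. Then $e_i\uparrow1-z$ and $\tau(e_i-e_{i-1})\leq\eps$. If $w_i=t_jw_k$, then $k<i$ and $e_i$ is the join of $e_{i-1}$ and the range projection of $x_je_k$.

Let $b$ consist of $z$, the $zx_j$, the $e_i$, and generators of a maximal abelian subalgebra of $M(1-z)$ containing the $e_i$. We have the relations
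\[
zt_j-zx_j,\qquad(1-e_i)t_je_k\quad(w_i=t_jw_k),
\]
and their adjoints. Let $\mathcal K\subseteq\cH^d$ be the common kernel of their Jacobians. Let $D\xi=([x_j,\xi])_j$. The map $D\colon\cH\to\cH^d$ is injective because $M$ is diffuse.

Suppose $D\xi\in\mathcal K$ and $[e_0,\xi]=0$. The first relations give $D(z\xi)=D(\xi z)=0$, so $z\xi=\xi z=0$. Put $\delta=[\,\cdot\,,\xi]$, and assume inductively that $\delta$ vanishes on $e_0,\dots,e_{i-1}$. Apply $\delta$ to $(1-e_i)x_je_k=0$ and to $e_ie_{i-1}=e_{i-1}$. We get $\delta(e_i)x_je_k=0$ and $\delta(e_i)e_{i-1}=0$, and hence $\delta(e_i)e_i=0$. The adjoint relations give $e_i\delta(e_i)=0$, so $\delta(e_i)=0$. It follows that $\xi$ lies in $\bigoplus_i(e_i-e_{i-1})\cH(e_i-e_{i-1})$, which has dimension at most $\eps$.

The condition $[e_0,\xi]=0$ has codimension at most $2\eps$, so $\dim D^{-1}(\mathcal K)\leq3\eps$. By additivity of dimension, $\dim(\mathcal K\cap\overline{\ran D})\leq3\eps$. The space of $\zeta$ in the definition of $\beta_q(x)$ contains $\overline{\ran D}$ with codimension $\beta_q(x)$. Its intersection with $\mathcal K$ therefore has dimension at most $\beta_q(x)+3\eps$.
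\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume the series converges, so that $\beta_p(x)\to0$. Let $\eps<1/3$ and take $b$ from Lemma \ref{lem:gauge}. As $b$ lies in $W^*(x)$, Kaplansky's theorem shows that sufficiently good microstates for $x$ extend to arbitrarily good microstates for $(x,b)$. Thus $h_{2\eta}(x:x)=h_{2\eta}(x:x,b)$. By \eqref{eq:chain}, (F1) and Proposition \ref{prop:count},
\[
h_{2\eta}(x:x)\leq\sum_{q<p}(\beta_q(x)+3\eps)\log\Bigl(1+\frac1q\Bigr)+\psi_\eta(\beta_p(x)+3\eps).
\]
Let $\eps\to0$, then $p\to\infty$, then $\eta\to0$. The last assertion follows from $\beta_q(x)\leq d-1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:groups}]
Let $\pi$ be the projective representation generating $M$, and let $u_1,\dots,u_d$ be the images of the generators. Let $x$ consist of their $2d$ real and imaginary parts. Conjugation by $\pi$ is a unitary representation of $G$ on $\cH$.

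If $\delta_\zeta$ kills the relations $u_j^*u_j=u_ju_j^*=1$, then $w\mapsto\delta_\zeta(w)w(u)^*$ is a cocycle on the free group, and it determines $\zeta$. Hence $\beta_2(x)\leq d-1$. For each relator $w$, the element $w(u)$ is a scalar. If $\delta_\zeta$ also kills these relations, the cocycle descends to $G$. Thus
\[
\beta_l(x)\leq\dim Z^1(G,\cH)-1.
\]
In case (ii), every cocycle is inner by the Delorme--Guichardet theorem, so $\beta_l(x)=0$. In case (i), the unitaries $\pi(g)\otimes(\pi(g)^*)^{\op}$ generate a trace-preserving copy of $L(G)$. The space $Z^1(G,\cH)$ is the kernel of the Fox matrix, which has entries in $\mathbb ZG$. Its dimension is therefore $\dim_{L(G)}Z^1(G,\ell^2G)=\beta_1^{(2)}(G)+1=1$, and again $\beta_l(x)=0$. Theorem \ref{thm:main} now gives
\[
h(M)\leq(2d-1)\log2+(d-1)\log(l/2)\leq d\log(2l).\qedhere
\]
\end{proof}

\begin{rem}
Let $G$ be any infinite finitely generated group, and let $G_l$ be presented by its relators of length at most $l$. The same argument shows that $L(G)$ is strongly $1$-bounded whenever $\sum_ll^{-1}(\dim_{L(G)}Z^1(G_l,\ell^2G)-1)<\infty$.
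\end{rem}

\section{Critical points and Property (T)}\label{sec:critical}

A critical point of \eqref{eq:energy} satisfies as many equations as it has variables, and the Jacobian of these equations is the Hessian. We show that a small change of $\varphi$ makes the kernel of the Hessian small at all critical points simultaneously.

\subsection{Perturbing the Hessian}

Write $\varphi^{\mathsf t}(s,t)=\varphi(t,s)$. For a dyadic system $e$ and $u\in\cU(M)^d$, define $\Theta_u(\varphi)\in\bM_d(M\overline\otimes M^{\op})$ by
\[
(\Theta_u(\varphi)\zeta)_j=u_j^*\bigl(\varphi\#(u_j\zeta_j)\bigr)+\bigl(\varphi^{\mathsf t}\#(\zeta_ju_j^*)\bigr)u_j.
\]
Let $\tr$ be the normalized trace on this algebra. Say that $T\in\bM_d(M\odot M^{\op})$ has \emph{complexity at most $K$} if each entry is a sum of at most $K$ elementary tensors of contractions.

\begin{lemm}\label{lem:perturb}
Given $d,K$ and $\eps,\beta>0$, there is a step function $\chi\in\cF$ with $\norm\chi_\infty<\eps$ such that
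\[
\tr\ker(T+\Theta_u(\chi))\leq\beta
\]
for all $M,e,u$ and all self-adjoint $T$ of complexity at most $K$.
\end{lemm}

\begin{proof}
Let $N(\chi)$ be the supremum of the left side over the data $(M,e,u,T)$. Suppose that the infimum $\beta_0$ of $N(\chi)$, over step functions of norm less than $\eps$, is positive. Put $\gamma=\beta_0/4$ and choose such a $\chi$ with $N(\chi)<\beta_0+\gamma^2/2$. The data are closed under ultraproducts, so the spectral measures of the operators $A=T+\Theta_u(\chi)$ form a compact set. Hence there is $\theta>0$ with
\begin{equation}\label{eq:window}
\tr1_{(-\theta,\theta)}(A)\leq\beta_0+\gamma^2/2
\end{equation}
for all data. Fix $t>0$ with $\norm\chi_\infty+t<\eps$ and $t(1+2/\gamma)<\theta$.

Choose $\{0,1\}$-valued step functions $\sigma_m$ such that the integral operators on $L^2[0,1]$ with kernels $\sigma_m-\gamma$ tend to $0$ in norm. Independent Bernoulli values on a fine grid will do. Then $(\tau\otimes\tau)((\sigma_m-\gamma)(y\otimes y'^{\op}))\to0$ uniformly over contractions $y,y'$, as one sees by taking conditional expectations onto $W^*(e)$. The operator $P_m=\frac12\Theta_u(\sigma_m)$ is thus an average of two projections whose traces tend to $\gamma$. For each $k$, $\tr((P_m-\gamma)A^k)\to0$ uniformly in the data.

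Since $N(\chi+t\sigma_m/2)\geq\beta_0$, we can choose data for each $m$ with $\tr\ker(A_m+tP_m)\geq\beta_0-1/m$. Pass to the ultraproduct of the algebras $\bM_d(M_m\overline\otimes M_m^{\op})$. We obtain a self-adjoint $A$ satisfying \eqref{eq:window}, a positive contraction $P$ and a projection $Q$ with
\[
(A+tP)Q=0,\qquad\tr Q\geq\beta_0,\qquad\tr\ker P\geq1-2\gamma,\qquad\mathbb E_{W^*(A)}(P)=\gamma.
\]
Let $E$ be the kernel projection of $A$. It dominates $Q\wedge\ker P$, so $\tr E\geq2\gamma$. Since $\tr(EPE)=\gamma\tr E$, the projection $E'=1_{[\gamma/2,1]}(EPE)$ has trace at least $\frac\gamma2\tr E\geq\gamma^2$. Also $EPQ=-t^{-1}EAQ=0$. For $\xi\in\ran Q$ and $\xi'\in\ran E'$, it follows that
\[
\tfrac\gamma2\norm{\xi'}\leq\norm{EP(\xi+\xi')}\leq\norm{\xi+\xi'},\qquad
\norm{A(\xi+\xi')}\leq t\norm\xi\leq t(1+2/\gamma)\norm{\xi+\xi'}.
\]
So $Q\wedge E'=0$ and $\norm{A(Q\vee E')}<\theta$. This forces $\tr1_{(-\theta,\theta)}(A)\geq\beta_0+\gamma^2$, contradicting \eqref{eq:window}.
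\end{proof}

By \eqref{eq:chain}, Theorem \ref{thm:critical} follows from the next statement, applied with $s$ the tuple of coefficients of $V$. We give $u$ and $e$ the cutoff $1$.

\begin{prop}\label{prop:critical}
There is a dense $G_\delta$ set $\cG\subseteq\cF$ with the following property. Let $s$ be a finite tuple, and let $V$ be a $*$-polynomial in $u$ and $s$ of degree at most $p$ in $u$, where $p\geq2$. If $\varphi\in\cG$ and $u\in\cU(M)^d$ is critical for \eqref{eq:energy}, then $k_\eta(u\mid s,e)\leq d\log(2p)$ for every $\eta>0$.
\end{prop}

\begin{proof}
Let $\nabla_jV$ be the polynomial, of degree at most $p-1$ in $u$, that gives the gradient of $\Re\tau(V)$ in $u_j$. Put $G_j=\nabla_jV+\varphi\#u_j\in L^2(M)$. The derivative of \eqref{eq:energy} along $u_j\exp(ita_j)$, for self-adjoint $a_j$, is $\frac1{2i}\sum_j\tau(a_jf_j)$, where
\[
f_j=u_j^*G_j-G_j^*u_j.
\]
So $u$ is critical exactly when $f=0$. Note that $\norm f_2$ is jointly continuous in $\varphi$, the coefficients of $V$, and the law of $(u,s,e)$.

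Fix integers $d,p,m$ and a rational $\eta>0$. Let $\mathcal L$ be the compact set of pairs $(V,\ell_{u,s,e})$ in which $s$ has $m$ entries with cutoff $m$, and the total degree and the coefficients of $V$ are bounded by $m$. Call $\varphi$ \emph{bad} if some pair in $\mathcal L$ has $f=0$ and $k_\eta(u\mid s,e)\geq d\log(2p)+\eta$. By compactness and upper semicontinuity, the bad set is closed. It suffices to show that it has empty interior. Indeed, we then let $\cG$ be the complement of the union of these countably many sets, and use that $k_\eta$ increases as $\eta$ decreases.

Let $\varphi$ be a step function and $u$ a critical point. Then the $f_j$ are relations over $(s,e)$ of degree at most $p$. The derivations killing the unitarity relations are given by $\delta(u_j)=u_j\zeta_j$ and $\delta(u_j^*)=-\zeta_ju_j^*$, with $\zeta\in\cH^d$. Thus $\nu_1\leq2d$ and $\nu_2\leq d$. For these derivations $\delta(f)=J\zeta$, where
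\[
J=T_V+\Theta_u(\varphi)-\operatorname{diag}(c_j^*\otimes1+1\otimes c_j^{\op}),\qquad c_j=u_j^*(\varphi\#u_j),
\]
and $T_V$ has complexity bounded over $\mathcal L$.

The operator $J$ is self-adjoint. To see this, note that $u$ is still critical in $\widetilde M=M*L^\infty[0,1]$. There, $J$ preserves self-adjoint tuples, and $\frac12\sum_j\tau(a'_j(Ja)_j)$ is the Hessian of \eqref{eq:energy}, which is symmetric in $a$ and $a'$. So $J$ is self-adjoint on $L^2(\widetilde M)^d$, and this bimodule contains $\cH^d$.

Now fix a step function $\varphi_0$ and $\eps,\beta\in(0,1)$. Consider $\varphi=\varphi_0+\chi$, where $\chi$ is a step function of norm less than $\eps$. We have $\norm{c_j}_2\leq\norm{\varphi_0}_\infty+1$. Cutting off the large singular values of $c_j$ and taking a real part, we find a self-adjoint $T$ such that the support of $J-\Theta_u(\chi)-T$ has trace at most $\beta$. The complexity of $T$ is bounded by a number $K$ depending only on $\mathcal L,\varphi_0,\beta$.

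Choose $\chi$ by Lemma \ref{lem:perturb} for this $K$. Then every critical pair in $\mathcal L$ has $\nu_p\leq2d\beta$. Proposition \ref{prop:count} gives
\[
k_\eta(u\mid s,e)\leq2d\log2+d\log(p/2)+\psi_\eta(2d\beta),
\]
which is less than $d\log(2p)+\eta$ if $\beta$ is small. So $\varphi_0+\chi$ is not bad.
\end{proof}

\subsection{Property (T) factors}\label{sec:T}

We now recover the remaining class of examples in \cite[Theorem 1.1]{HJK1}.

\begin{cor}
A diffuse Property (T) algebra with finite-dimensional center is strongly $1$-bounded.
\end{cor}

\begin{proof}
By (F4), we may assume $M$ is a $\mathrm{II}_1$ factor. By \cite[Proposition 1]{CJ}, there are generators $u\in\cU(M)^d$ and $\gamma>0$ such that each vector $\xi$ of a Hilbert $M$-$M$-bimodule is within $\gamma^{-1}\norm{u\xi-\xi u}$ of a central vector. Let $\cM=M^\omega$; then $M'\cap\cM=\bC$. Fix a hyperfinite $\mathrm{II}_1$ subfactor $\cR\leq M$ and a dyadic system $e$ in $M$.

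For $v\in\cU(\cM)^d$, let $\rho(v)$ be its $\norm\cdot_2$-distance from the unitary orbit of $u$. If $\ell_v=\ell_u$ and $\rho(v)<\gamma$, then some nonzero vector of $L^2(\cM)$ intertwines $u$ and $v$. Its polar part is unitary because $M'\cap\cM=\bC$, so $\rho(v)=0$. The range of $v\mapsto(\rho(v),\ell_{v,e})$ on $\cU(\cM)^d$ is the closure of its range on $\cU(M)^d$, and so is compact. Hence there are $p\geq2$ and $c>0$ such that
\[
W(v):=\sum_{|w|\leq p}|\tau(w(v))-\tau(w(u))|^2\geq c\qquad\text{when }\gamma/4\leq\rho(v)\leq\gamma/2,
\]
the sum being over $*$-monomials.

Take $\varphi\in\cG$ with $d\norm\varphi_\infty<c$. By the same compactness, $W(v)+\frac12\sum_j\ang{\varphi\#v_j,v_j}$ attains its minimum on $\{\rho\leq\gamma/2\}$. Comparison with $u$ shows that a minimizer $v$ has $\rho(v)<\gamma/4$, so it is a critical point. Linearizing the squares at $v$, we see that $v$ is also critical for a function of the form \eqref{eq:energy}. By Theorem \ref{thm:critical}, the algebra $N=W^*(e,v)$ has $h(N:\cM)\leq d\log(2p)$.

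After conjugating $N$, assume $\norm{v-u}_2<\gamma/4$. The Jones projection of $N$ then satisfies $\norm{ue_N-e_Nu}<\gamma$ in $L^2\ang{\cM,e_N}$, so that bimodule has a nonzero $M$-central vector. Popa's intertwining theorem \cite[Theorem 2.1]{P} provides projections $q\in M$ and $q'\in N$, a unital normal $*$-homomorphism $\theta\colon qMq\to q'Nq'$, and a nonzero partial isometry $w\in q\cM q'$ with $yw=w\theta(y)$. We may take $q\in\cR$, and $ww^*=q$ by irreducibility.

The projection $z=w^*w$ commutes with the diffuse subalgebra $\theta(qMq)\oplus(1-q')N(1-q')$ of $N$. By (F3), $N_1=W^*(N,z)$ has $h(N_1:\cM)=h(N:\cM)$. Separable diffuse abelian subalgebras of an ultrapower of a $\mathrm{II}_1$ factor are unitarily conjugate. So $w$ extends to a unitary $\tilde w$ that carries a diffuse subalgebra of $(1-z)N_1(1-z)$ into $(1-q)\cR(1-q)$. Then $\tilde wN_1\tilde w^*$ contains $qMq$ and meets $\cR$ diffusely, and its join with $\cR$ contains $M$. By (F1) and (F2), $h(M)\leq d\log(2p)$.
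\end{proof}

\section{Factors with finite positive entropy}\label{sec:examples}

We first find a polynomial function on $\cU(n)$ with a dense and stable set of local maxima. Its coefficients are random matrices, which would contribute infinite entropy. We therefore encode these coefficients by local maxima of a second such function in a much smaller dimension, and repeat.

\subsection{A polynomial with many local maxima}

\begin{lemm}\label{lem:peaks}
Let $p$ be sufficiently large and $\rho=p^{-1/10000}$. There are $k,K$ and $*$-monomials $w_1,\dots,w_K$ in $t,b_1,\dots,b_k$, of degree at most $p$ in $t$, with the following property. Let $a$ be a power of $2$, and let $n$ be a sufficiently large power of $2$. Then there are signed permutation matrices $b_1,\dots,b_k$ and matrices $S_1,\dots,S_K$ in $\bM_n(\bC)$ such that:
\begin{enumerate}[(i)]
\item $\norm{S_i}\leq3$, and each of the $a^2$ blocks of size $n/a$ of each $S_i$ has norm at most $3/\sqrt a$;
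\item if a continuous function on $\cU(n)$ is uniformly within $1$ of
\[
H_S(X)=K^{-1/2}\sum_{i=1}^K\Re\tr_n(S_i^*w_i(X,b)),
\]
then its local maxima are $2\rho$-dense in $\cU(n)$ for $\norm\cdot_2$.
\end{enumerate}
\end{lemm}

\begin{proof}
\emph{Step 1. We choose the monomials.} Fix $\lambda>0$ with $(1+\lambda)^p\leq1.01$. Let $\mathsf P$ be the orthogonal projection of $\bM_n(\bC)$ onto the scalars, and $\mathsf E$ the projection onto the commutant of the permutation matrices. By Kassabov's theorem \cite{K}, the symmetric groups have generating sets of bounded size whose Cayley graphs are uniform expanders. Taking a power of the lazy random walk, we get a list of permutation matrices $\pi_i$, of length independent of $n$, such that the average of the $\Ad\pi_i$ is within $\lambda/3$ of $\mathsf E$.

Let $z$ be a diagonal sign matrix of trace zero. The range of $\mathsf E$ is spanned by $1$ and the matrix with zero diagonal and all other entries $1$. From this, $\norm{\mathsf E(\Ad z)\mathsf E-\mathsf P}=1/(n-1)$. Let $b_1,\dots,b_k$ list the products $\pi_iz\pi_j$. For large $n$,
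\[
\mathsf T:=\frac1k\sum_i\Ad b_i=\mathsf P+\mathsf T',\qquad\mathsf{PT}'=\mathsf T'\mathsf P=0,\qquad\norm{\mathsf T'}\leq\lambda.
\]
Let $w_1,\dots,w_K$ list the $K=(4k)^p$ words $t_1b_{i_1}\cdots t_pb_{i_p}$, where each $t_j$ runs through the list $(t,t^*,1,1)$.

For $X,Y\in\cU(n)$, put $\Delta=\norm{X-Y}_2$ and $\mathsf U\xi=\frac14(X\xi Y^*+X^*\xi Y+2\xi)$. Then
\[
\kappa(X,Y):=\frac1K\sum_i\tr_n(w_i(X,b)w_i(Y,b)^*)=\ang{(\mathsf{UT})^p1,1}.
\]
The operator $\mathsf U$ is a self-adjoint contraction with $\ang{\mathsf U1,1}=1-\Delta^2/4$ and $\norm{(1-\mathsf P)\mathsf{UP}}\leq\Delta/2$. Expand each $\mathsf T$ as $\mathsf P+\mathsf T'$. Every term that involves $\mathsf T'$ contains both a factor $\mathsf{PU}(1-\mathsf P)$ and a factor $(1-\mathsf P)\mathsf{UP}$. Hence
\begin{equation}\label{eq:kernel}
|\kappa(X,Y)-(1-\Delta^2/4)^p|\leq\Delta^2/400.
\end{equation}

\emph{Step 2. High points are dense.} Let the $S_i$ be independent centered Gaussian vectors with covariance $n^{-2}$ in the real Hilbert space $(\bM_n(\bC),\norm\cdot_2)$. Their entries have variance $2/n$, so (i) holds with probability tending to $1$, by (G1).

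Put $L=\log p$ and $r=p^{-0.45}$. The process $H=H_S$ has covariance $n^{-2}\Re\kappa$ and variance $n^{-2}$. By \eqref{eq:kernel},
\[
\mathbb E|H(X)-H(Y)|^2\leq pn^{-2}\Delta^2,\qquad\Re\kappa(X,Y)\leq0.02\quad\text{if }\Delta\geq r.
\]
In what follows, $O(1)$ denotes universal constants. By (G3), a ball of radius $\rho/2$ contains an $r$-separated set of size $\exp(n^2(0.4499L-O(1)))$. Compare $H$ on this set with independent Gaussians of variance $0.98n^{-2}$. By (G2), its expected maximum is at least $0.93\sqrt L$ for large $p$ and $n$. The maximum is below $0.9\sqrt L$ with probability at most $\exp(-0.00045Ln^2)$.

There is a $\rho/2$-net in $\cU(n)$ of size $\exp(n^2(0.0001L+O(1)))$. By a union bound, the set $\{H\geq0.9\sqrt L\}$ is $\rho$-dense with probability tending to $1$.

\emph{Step 3. No two high points are at distance $r$.} By (G3), the set of pairs $(X,Y)$ with $\Delta=r$ splits into $\exp(n^2(0.55L+O(1)))$ pieces, on each of which $X$ and $Y$ are confined to balls of radius $p^{-1/2}$. By comparison with the linear process $\sqrt p\,\Re\tr_n(S_1^*X)$, the expected supremum of $H$ on such a ball is at most $\mathbb E\norm{S_1}_2\leq2$.

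The variable $\frac12(H(X)+H(Y))$ has variance at most $0.51n^{-2}$. So the probability that it reaches $0.8\sqrt L$ on a given piece is at most
\[
\exp\bigl(-n^2(0.8\sqrt L-2)^2/1.02\bigr)\leq\exp(-0.6Ln^2).
\]
With probability tending to $1$, no two points of $\{H\geq0.8\sqrt L\}$ are at distance $r$.

Fix $S$ with all these properties, and suppose $H(X)\geq0.9\sqrt L$. Then $H<0.8\sqrt L$ on the sphere of radius $r$ about $X$. As $0.1\sqrt L>2$, a continuous function within $1$ of $H$ attains its maximum over the closed ball at an interior point. Since $r\leq\rho$, this proves (ii).
\end{proof}

\subsection{The construction}

Fix $\varphi\in\cG$ with $\norm\varphi_\infty\leq1$. When $n$ is a power of $2$, identify the diagonal of $\bM_n(\bC)$ with the step functions of mesh $1/n$. Let $\varphi\#$ act as Schur multiplication by the averages of $\varphi$ over the squares of side $1/n$. Approximating $\varphi$ uniformly by step functions shows that the critical point equations pass to limits in law as $n\to\infty$.

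\begin{proof}[Proof of Theorem \ref{thm:values}]
Fix $d\geq2$ and a large $p$.

\emph{Step 1. We choose parameters.} Let $p_1=p$. Given $p_j$, let $K_j$ and $\rho_j$ be as in Lemma \ref{lem:peaks}, and choose $p_{j+1}$ so large that
\begin{equation}\label{eq:precision}
6\rho_{j+1}\sqrt{K_j}\leq\tfrac12.
\end{equation}
Let $V_j=K_j^{-1/2}\sum_is_i^*w_i(u,b)$ be the corresponding polynomial in one unitary variable $u$. Let $\cC_j$ be the compact set of laws of $(u,s,b,e)$ such that $\norm{s_i}\leq3$, the $b_i$ are unitary, $e$ is a dyadic system, and $u$ is critical for $V_j$ and $\varphi$. By Proposition \ref{prop:critical}, $k_\eta<c_j:=\log(2p_j)+1$ on $\cC_j$. Let $\cO_j(\eta)$ and $\theta_j(\eta)$ be given by Lemma \ref{lem:uniform}. Define
\[
\eta_{i,1}=1/i,\qquad\eta_{i,j+1}=\min\bigl(1/i,\ \theta_j(\eta_{i,j})/4\bigr).
\]
Now choose powers of two $1=m_1<m_2<\cdots$ such that
\begin{equation}\label{eq:summable}
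\frac{2K_j}{m_j^2}\Bigl(c_{j+1}+2\log\frac4{\eta_{j,j+1}}\Bigr)\leq2^{-j}\qquad(j\geq2).
\end{equation}
This is possible because the numbers $K_j$, $c_j$ and $\eta_{i,j}$ have already been fixed.

Put $a_j=m_{j+1}/m_j$, $d_1=d$ and $d_{j+1}=2K_ja_j^2$. \emph{Level $j$} will consist of $d_j$ unitaries of size $n/m_j$. Define a map $\mathsf A_j$ from $d_{j+1}$ matrices of size $n/m_{j+1}$ to $K_j$ matrices of size $n/m_j$ as follows. Group the inputs in pairs $(v,v')$. Use the matrices $\frac32a_j^{-1/2}(v+v')$ as the blocks of $K_j$ block matrices with $a_j\times a_j$ blocks. Then truncate the singular values of each at $3$.

Truncation is given by continuous functional calculus. It is also the nearest point projection onto a convex set, and hence contracts $\norm\cdot_2$. Consequently:
\begin{equation}\label{eq:lipschitz}
\text{if each input of $\mathsf A_j$ moves by at most $\eps$, then each output moves by at most $3\eps$.}
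\end{equation}
Here each $2$-norm is normalized in its own dimension. Every contractive matrix is an average of two unitaries. So each $S$ satisfying Lemma \ref{lem:peaks}(i) with $a=a_j$ is the image of a unitary tuple under $\mathsf A_j$.

\emph{Step 2. We define $M$ and bound its entropy from below.} Fix a depth $i$ and a large power of two $n$. For $j\leq i$, apply Lemma \ref{lem:peaks} with $p_j$ and $a_j$ in dimension $n/m_j$. This gives $b^{(j)}$ and $S^{(j)}=\mathsf A_j(v^{(j+1)})$, with $v^{(j+1)}$ a unitary tuple.

Set $u^{(i+1)}=v^{(i+1)}$ and proceed downward. Suppose that each entry of $u^{(j+1)}$ is within $2\rho_{j+1}$ of the corresponding entry of $v^{(j+1)}$. By \eqref{eq:precision} and \eqref{eq:lipschitz}, the function
\[
X\mapsto H_{\mathsf A_j(u^{(j+1)})}(X)+\tfrac12\ang{\varphi\#X,X}
\]
is within $1$ of $H_{S^{(j)}}$, so its local maxima are $2\rho_j$-dense. If $j\geq2$, let the entries of $u^{(j)}$ be local maxima within $2\rho_j$ of those of $v^{(j)}$. If $j=1$, allow $u^{(1)}$ to be any $d$-tuple of local maxima.

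Place $u^{(j)}$ and $b^{(j)}$ in the upper left corner of $\bM_n(\bC)$. The \emph{base coordinates} are the $b^{(j)}$, the dyadic diagonal projections, and the matrix units of the algebras $\bM_{m_j}(\bC)\otimes1$. Together with the $u^{(j)}$ they form a countable family, in which we set the undefined entries to $0$. Let $i=i(n)$ tend slowly to infinity. Let $\Omega_n$ be the set of families obtained as $u^{(1)}$ varies.

Suppose the level-one coordinates of $\Omega_n$ are orbitally covered by $N$ balls of radius $\rho_1$. Using a $\rho_1$-net of conjugating unitaries, we can cover $\cU(n)^d$ by $N(C/\rho_1)^{n^2}$ products of balls of radius $6\rho_1$. By (G3),
\[
n^{-2}\log N\geq(d-1)\log(1/\rho_1)-O(d)\geq2cd\log p
\]
for a universal $c>0$.

The limit laws of the sets $\Omega_n$ form a compact set, and every neighborhood of this set contains the laws of all members of $\Omega_n$ for large $n$. Some limit law $\ell_z$ must therefore have $h_{\rho_1}(u^{(1)}:z)\geq2cd\log p$; otherwise a finite subcover would contradict the last estimate. Let $M=W^*(z)$ be its GNS algebra, and keep the same names for the coordinates. Then $M$ is diffuse and Connes-embeddable, and
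\begin{equation}\label{eq:lower}
h(M)\geq2cd\log p.
\end{equation}
Let $q_j=e_{[0,1/m_j)}$. In $q_jMq_j$, each entry of $u^{(j)}$, together with $\mathsf A_j(u^{(j+1)})$, $b^{(j)}$ and the rescaled dyadic system, has its law in $\cC_j$.

\emph{Step 3. We bound the entropy from above.} Let $B_0$ be generated by the base coordinates. It is generated by $e$ and by unitaries that are limits of signed permutation matrices. The conjugates of the $e_I$ under the group these unitaries generate all commute, because they do so in the matrix models. So $B_0$ has a diffuse regular abelian subalgebra, and $h(B_0:M)\leq0$ by (F1) and (F3).

Fix $i\geq2$. We cover the microstates for $z$ in a sufficiently small neighborhood, for all large $n$. Any finite set of base coordinates can be orbitally covered, to any prescribed precision, with $e^{n^2}$ centers. By stability of matrix units, we may take the matrix units of $\bM_{m_{i+1}}(\bC)$ at each center to be the standard ones, of rank $\lfloor n/m_{i+1}\rfloor$. The boundedly many leftover rows and columns are negligible in $\norm\cdot_2$.

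Conjugate a microstate close to a center. For $j\leq i+1$, compress its level-$j$ coordinates to the standard corner, and call the result $U^{(j)}$. If the neighborhood and the base precision are small enough, compression changes each coordinate by less than $1/i$. Moreover, for $j\leq i$, each entry of $U^{(j)}$, together with $\mathsf A_j(U^{(j+1)})$ and the compressed base coordinates, then has its law in $\cO_j(\eta_{i,j})$.

We cover the levels in decreasing order. By a volume estimate, specifying each entry of $U^{(i+1)}$ to within $\eta_{i,i+1}$ requires at most
\[
\exp\Bigl(2n^2\,\frac{d_{i+1}}{m_{i+1}^2}\log\frac4{\eta_{i,i+1}}\Bigr)
\]
choices in all. Suppose each entry of $U^{(j+1)}$ has been specified to within $\eta_{i,j+1}$. By \eqref{eq:lipschitz}, each entry of $\mathsf A_j(U^{(j+1)})$ is known to within less than $\theta_j(\eta_{i,j})$. So are the finitely many relevant base coordinates, by our choice of centers. Lemma \ref{lem:uniform} then specifies each entry of $U^{(j)}$ to within $\eta_{i,j}$, with at most $\exp(n^2c_jd_j/m_j^2)$ choices in all.

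Now $d_{j+1}/m_{j+1}^2=2K_j/m_j^2$. By \eqref{eq:summable}, the levels $3,\dots,i+1$ together contribute at most $e^{n^2}$ choices. We have determined every coordinate of the first $i$ levels to within $2/i$, using at most
\[
\exp\bigl(n^2(dc_1+2K_1c_2+2)\bigr)
\]
choices. This bound does not depend on $i$, so
\begin{equation}\label{eq:upper}
h(M)\leq dc_1+2K_1c_2+2<\infty.
\end{equation}
Let $B$ be generated by $B_0$ and the levels $j\geq2$. Stopping the count at level $2$ gives $0\leq h(B:M)\leq2K_1c_2+2$, a bound independent of $d$. We have $M=W^*(B,u^{(1)})$, and $u^{(1)}$ is a critical point as in Theorem \ref{thm:critical}, with $V$ the sum of $d$ copies of $V_1$. For large $d$, \eqref{eq:lower} therefore proves the sharpness assertion.

\emph{Step 4. We pass to factors.} Write $M$ as the direct sum of countably many $\mathrm{II}_1$ factors and an algebra that is zero or has diffuse center. By \eqref{eq:lower}, (F3) and (F4), one of the factors, say $N$, has $h(N)>0$. By \eqref{eq:upper} and (F4), $h(N)<\infty$. The amplifications of $N$ then realize every value in $(0,\infty)$.
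\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:trace}]
Choose factors $N_j$ with $h(N_j)=j4^j$, and let $M=\bigoplus_{j\geq1}N_j$. By (F4), the weights $2^{-j}$ give $h(M)\geq j$ for every $j$. The weights $3\cdot4^{-j}$ give $h(M)\leq9\sum_jj4^{-j}<\infty$.
\end{proof}

\begin{thebibliography}{HJK21b}

\bibitem[AT07]{AT} R. J. Adler and J. E. Taylor, \emph{Random fields and geometry}, Springer, 2007.

\bibitem[AB\v C13]{ABC} A. Auffinger, G. Ben Arous and J. \v Cern\'y, \emph{Random matrices and complexity of spin glasses}, Comm. Pure Appl. Math. 66 (2013).

\bibitem[Cha89]{Ch} M. Chardin, \emph{Une majoration de la fonction de Hilbert et ses cons\'equences pour l'interpolation alg\'ebrique}, Bull. Soc. Math. France 117 (1989).

\bibitem[CJ85]{CJ} A. Connes and V. Jones, \emph{Property T for von Neumann algebras}, Bull. London Math. Soc. 17 (1985).

\bibitem[DS01]{DS} K. R. Davidson and S. J. Szarek, \emph{Local operator theory, random matrices and Banach spaces}, Handbook of the geometry of Banach spaces I, North-Holland, 2001.

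\bibitem[Gam21]{Ga} D. Gamarnik, \emph{The overlap gap property: a topological barrier to optimizing over random structures}, Proc. Natl. Acad. Sci. USA 118 (2021).

\bibitem[Hay18]{H} B. Hayes, \emph{1-bounded entropy and regularity problems in von Neumann algebras}, Int. Math. Res. Not. (2018); arXiv:1505.06682.

\bibitem[HJK21a]{HJK1} B. Hayes, D. Jekel and S. Kunnawalkam Elayavalli, \emph{Property (T) and strong 1-boundedness for von Neumann algebras}, arXiv:2107.03278.

\bibitem[HJK21b]{HJK2} B. Hayes, D. Jekel and S. Kunnawalkam Elayavalli, \emph{Vanishing first cohomology and strong 1-boundedness for von Neumann algebras}, arXiv:2110.12324.

\bibitem[HJK23]{HJK3} B. Hayes, D. Jekel and S. Kunnawalkam Elayavalli, \emph{Consequences of the random matrix solution to the Peterson--Thom conjecture}, arXiv:2308.14109.

\bibitem[HK26]{HK} B. Hayes and S. Kunnawalkam Elayavalli, \emph{Strongly 1-bounded inner amenable groups}, arXiv:2603.14359.

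\bibitem[Hei83]{He} J. Heintz, \emph{Definability and fast quantifier elimination in algebraically closed fields}, Theoret. Comput. Sci. 24 (1983).

\bibitem[Jun07]{J07} K. Jung, \emph{Strongly 1-bounded von Neumann algebras}, Geom. Funct. Anal. 17 (2007).

\bibitem[Jun16]{J16} K. Jung, \emph{The rank theorem and $L^2$-invariants in free entropy: global upper bounds}, arXiv:1602.04726.

\bibitem[JS07]{JS} K. Jung and D. Shlyakhtenko, \emph{Any generating set of an arbitrary property T von Neumann algebra has free entropy dimension $\leq1$}, J. Noncommut. Geom. 1 (2007).

\bibitem[Kas07]{K} M. Kassabov, \emph{Symmetric groups and expander graphs}, Invent. Math. 170 (2007).

\bibitem[Mac26]{Mac} C. MacMahon, \emph{1-bounded entropy for $C^*$-algebras}, arXiv:2608.15409.

\bibitem[Pop06]{P} S. Popa, \emph{Strong rigidity of $\mathrm{II}_1$ factors arising from malleable actions of $w$-rigid groups, I}, Invent. Math. 165 (2006).

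\bibitem[Sha00]{Shalom} Y. Shalom, \emph{Rigidity of commensurators and irreducible lattices}, Invent. Math. 141 (2000).

\bibitem[Shl21]{Sh} D. Shlyakhtenko, \emph{Von Neumann algebras of sofic groups with $\beta_1^{(2)}=0$ are strongly 1-bounded}, J. Operator Theory 85 (2021).

\bibitem[\c Ste04]{St} M. \c Stefan, \emph{Indecomposability of free group factors over nonprime subfactors and abelian subalgebras}, arXiv:math/0402108.

\bibitem[Sza82]{Sz} S. J. Szarek, \emph{Nets of Grassmann manifold and orthogonal group}, Proceedings of research workshop on Banach space theory, Univ. Iowa, 1982.

\bibitem[TD20]{TD} R. Tucker-Drob, \emph{Invariant means and the structure of inner amenable groups}, Duke Math. J. 169 (2020).

\bibitem[Van26]{W} \emph{Vanishing of the first $L^2$-Betti number and $W^*$-equivalence}, preprint, arXiv:2612.45955.

\bibitem[Voi96]{V} D. Voiculescu, \emph{The analogues of entropy and of Fisher's information measure in free probability theory III}, Geom. Funct. Anal. 6 (1996).

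\bibitem[YC04]{YC} Y. Yomdin and G. Comte, \emph{Tame geometry with application in smooth analysis}, Lecture Notes in Math. 1834, Springer, 2004.

\end{thebibliography}

\end{document}
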